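\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\hs}[1]{\left\Vert#1\right\Vert_{HS}}
\def\e{\mathrm e}
\def\im{\mathrm i}
\def\di{\mathrm d}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\Pr{\operatorname{Prob}}
\def\1{{\mathbf 1}}
\def\eps{\varepsilon}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\V{{\mathcal V}}
\def\Q{{\mathcal Q}}
\def\M{{\mathcal M}}
\def\J{{\mathcal J}}
\def\A{{\mathcal A}}

\begin{document}
\title[Localization on the Thouless scale]
{Localization on the Thouless Scale in Disordered Wires}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Anderson model on a wire with $W$ sites per cross
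section. Thouless predicted that its localization length grows at
most linearly in $W$. The best bound in the literature is
exponential in $W$. We prove the bound $W^{1+o(1)}$, at every energy
and disorder strength, for a class of positive single-site densities
which includes the Gaussian. For those with subexponential tails we
prove the bound $CW$. The argument has two parts. One is a
finite-volume criterion: localization follows once the mean
conductance is below a constant independent of $W$. It comes from the
weak-$L^1$ estimate for resolvents of dissipative operators, applied
to a single coupling of rank about $W^2$. The other is an upper bound
on the conductance of the form of Ohm's law.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Random Schr\"odinger operators on wires}

A long enough wire is an insulator, however weak its disorder. Our
question is how long it has to be. We study operators
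\begin{equation}\label{eq:H}
  H_\omega \ = \ A + V_\omega \qquad \text{in } \ell^2(\V),
  \qquad \V=\bigsqcup_{n\in\Z}\V_n ,
\end{equation}
where each \emph{slice} $\V_n$ has at most $W$ sites, $A$ is a fixed
real symmetric matrix which couples only equal or adjacent slices,
and $V_\omega$ multiplies by independent random variables $V_x$ with
a common density $\rho$. The disorder strength is included in $\rho$.
We write $n(x)$ for the index of the slice containing $x$.

In the standard example $\V=\Z\times\mathcal G$, with $\mathcal G$ a
graph of bounded degree on $W$ vertices, $A$ is the adjacency matrix,
and $\rho$ is Gaussian. This covers the strip
$\Z\times\{1,\dots,W\}$ and the bars $\Z\times\{1,\dots,M\}^{d-1}$,
for which $W=M^{d-1}$. The general conditions, $\A$, are in
Section~\ref{sec:assume}.

Thouless \cite{Th} argued as follows. By Ohm's law, a piece of length
$L$ has dimensionless conductance at most of order $W/L$.
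Localization should set in when this number drops below one. The
localization length should therefore be $O(W)$, and it should be of
exactly this order when the bulk material is a metal (see
\cite{Be}). For the Anderson model even a polynomial bound is listed
as a conjecture in \cite[Section~1.5]{Dr}. We prove both steps of
Thouless's argument.

\subsection{The localization length}\label{sec:main}

An \emph{interval} is a finite union $\Lambda$ of consecutive slices.
We denote the restriction of $H$ to it by $H^{(\Lambda)}$, and the
kernel of $(H^{(\Lambda)}-E)^{-1}$ by $G_\Lambda(x,y;E)$.

\begin{thm}\label{thm:main}
Let $H$ satisfy $\A$ and let $E_0<\infty$. For all $W\ge1$,
$|E|\le E_0$, intervals $\Lambda$ and $x,y\in\Lambda$,
\begin{equation}\label{eq:main}
  \E\big(|G_\Lambda(x,y;E)|^{1/12}\big)
  \ \le \ C\,\e^{-|n(x)-n(y)|/\xi} ,
\end{equation}
where $\xi$ may be chosen as follows.
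\begin{enumerate}
\item[(i)] $\xi=C_\eps W^{1+\eps}$, for any $\eps>0$.
\item[(ii)] $\xi=CW$, if for some $c>0$ and $0<\alpha<1$
\begin{equation}\label{eq:tail}
  \rho(v)\ \ge\ c\,\e^{-|v|^\alpha/c}\qquad (v\in\R).
\end{equation}
\item[(iii)] $\xi=W\exp\big(C_\beta(\log 2W)^\beta\big)$, for any
$\beta\in(1-1/\alpha,1)$, if \eqref{eq:tail} holds with
$\alpha\ge1$.
\end{enumerate}
The constants depend only on $\rho$, $E_0$, the number $\Delta$ in
$\A1$, and the indicated exponents.
\end{thm}

The Cauchy and Student laws (with at least one degree of freedom)
fall under (ii). Gaussians of any variance fall under (iii), with any
$\beta\in(1/2,1)$. The bound \eqref{eq:main} has two standard
consequences, which are derived in Section~\ref{sec:conseq}.

\smallskip
\noindent\emph{(1) Dynamical localization.} With $\J=(-E_0,E_0)$ and
the supremum taken over Borel functions,
\begin{equation}\label{eq:dyn}
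  \E\Big(\sup_{|h|\le1}
  |\langle\delta_x,h(H)P_\J(H)\delta_y\rangle|\Big)
  \ \le\ C\,\e^{-|n(x)-n(y)|/(2\xi)} .
\end{equation}
The choice $h(H)=\e^{-\im tH}$ controls the time evolution uniformly
in $t$. The prefactor does not grow with $W$.

\smallskip
\noindent\emph{(2) The smallest Lyapunov exponent.} For the adjacency
matrix of $\Z\times\mathcal G$, let $\gamma_1\ge\dots\ge\gamma_W$ be
the non-negative Lyapunov exponents of the transfer matrices. Then
\begin{equation}\label{eq:lyap}
  \gamma_W(E)\ \ge\ 12/\xi\qquad(|E|\le E_0).
\end{equation}
Thus $\gamma_W\ge c_\eps W^{-1-\eps}$, and $\gamma_W\ge c/W$ in case
(ii).

\smallskip
The theorem does not cover compactly supported distributions, such as
the uniform one. We also prove no lower bound on the localization
length, so the optimality of the exponent $1$ remains a prediction.

\subsection{The reason for Hilbert--Schmidt norms}

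In the fractional moment method \cite{AM}, decay across a long wire
is obtained by joining pieces. If this is done site by site, each
joint costs a power of $W$. Ohm's law then yields localization only
at a length which is a higher power of $W$.

A similar difficulty occurs for continuum operators, where a local
coupling has infinite rank. Aizenman, Elgart, Naboko, Schenker and
Stolz resolved it with the following estimate, which they base on
earlier work of Naboko. We need only its matrix case.

\begin{lem}[{\cite[Lemma~3.1]{AENSS}}]\label{lem:weak}
There is a universal constant $C_0$ such that, for every square
matrix $K$ with $\Im K\le0$, all matrices $M_1,M_2$ of compatible
sizes, and all $t>0$,
\begin{equation}
  \big|\{c\in\R:\ \hs{M_1(K+c)^{-1}M_2}>t\}\big|
  \ \le\ \frac{C_0}{t}\hs{M_1}\hs{M_2}.
\end{equation}
\end{lem}

The size of $K$ does not enter. In our application $c$ is a common
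shift of the potential on about $W$ consecutive slices, and $M_1,M_2$
are the transmission matrices of the two pieces being joined. The
squared Hilbert--Schmidt norm of a transmission matrix is the
Landauer conductance. The lemma thus says that conductances multiply,
up to a random factor with bounded fractional moments.

\subsection{A finite-volume criterion}

A \emph{buffer} is an interval of $W+1$ slices. Throughout,
\begin{equation}
  \sigma\ :=\ 1/W .
\end{equation}
A \emph{sample of length $L$} is an interval $\Gamma$ made of a
buffer $B$, then $L$ slices, then a buffer $B'$. We make the two
buffers weakly absorbing and define the conductance as
\begin{equation}\label{eq:g}
  g_\Gamma(E)\ :=\ 4\hs{T_\Gamma}^2,\qquad
  T_\Gamma\ :=\ \sigma\,\1_{B'}\,
  \frac{1}{H^{(\Gamma)}-E-\im\sigma\1_{B\cup B'}}\,\1_B .
\end{equation}

\begin{thm}\label{thm:crit}
Assume $\A1$ and $\A2$. There are $g_*>0$ and $C<\infty$, depending
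only on $\Delta$ and $\rho$, with the following property. If
$E\in\R$, $L\ge1$, and $\E(g_\Gamma(E))\le g_*$ for all samples
$\Gamma$ of length $L$, then \eqref{eq:main} holds at $E$ with
$\xi=L+W+1$.
\end{thm}

\subsection{Ohm's law as an upper bound}

The map $z=(v+\im)/(v-\im)$ takes the standard Cauchy law to the
normalized arc length $m$ on the unit circle $\T$. It takes the law
of $V_x$ to $f\,\di m$, where
\begin{equation}\label{eq:f}
  f(z)\ =\ \pi(1+v^2)\rho(v).
\end{equation}
The set where $f$ is small is measured by
\begin{equation}
  \eps_r(q)\ :=\ \Big\Vert\frac{q}{q+f}\Big\Vert_{L^r(m)},
  \qquad q>0 .
\end{equation}
Since $f>0$ almost everywhere, $\eps_r(q)\to0$ as $q\to0$.

\begin{thm}\label{thm:ohm}
Assume $\A$, and let $1<r<\infty$ and $E_0<\infty$. There is
$C=C(\Delta,\rho,E_0,r)$ such that, for $|E|\le E_0$ and every sample
of length $L\ge W$,
\begin{equation}\label{eq:ohm}
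  \E\big(g_\Gamma(E)\big)\ \le\ C\,\frac WL\,
  \exp\Big(C\int_{(5WL)^{-4}}^{1}\eps_r(q)\,\frac{\di q}{q}\Big).
\end{equation}
\end{thm}

The exponential factor is always $(WL)^{o(1)}$. In case (ii) of
Theorem~\ref{thm:main} it is bounded, for $r$ close to $1$.

\subsection{Relation with earlier work}

At fixed $W$, positivity of $\gamma_W$ and localization on strips are
classical \cite{GM,KLS}. Those proofs give no dependence on $W$.
Bourgain \cite{Bo} obtained a bound on the localization length which
is exponential in $W$, up to logarithms in the exponent. It holds for
all bounded densities, and it is the best bound we know of in the
literature. Binder, Goldstein and Voda related the problem to
fluctuations of the Green function \cite{BGV1}, and bounded the sum
of the exponents from below \cite{BGV2}. Schulz-Baldes \cite{SB}
treated the limit of weak disorder at fixed width.

More is known when the hopping terms are random as well. For random
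band matrices Schenker \cite{Sch} proved a polynomial bound, and
Drogin \cite{Dr} reached the conjectured scale. Yin \cite{Yin}
determined the localization scale of the one-dimensional block
Anderson model, up to factors $W^{\eps}$. These models have of order
$W^2$ random variables per slice. The operator \eqref{eq:H} has at
most $W$.

The proof of Theorem~\ref{thm:crit} follows the scheme of
\cite{AENSS}: a geometric resolvent identity, comparison with a
reference potential, and Lemma~\ref{lem:weak}.

The proof of Theorem~\ref{thm:ohm} owes its framework to the OpenAI
manuscript \cite{OAI} on pure point spectrum in $\Z^2$ with uniform
disorder. From there we take the Dirichlet form of a scattering
matrix, the one-port comparison (Lemma~\ref{lem:close} below), and
the idea of thinning out absorbing sites by means of an approximately
Cauchy law. That manuscript also uses a version of
Lemma~\ref{lem:weak}, and it passes from vanishing of the Dirichlet
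form to fractional moment bounds in the plane. Further back lie
Lloyd's observation that a Cauchy potential averages to an imaginary
one \cite{Ll} (see \cite{Sa} for a martingale form), and B\"uttiker's
fictitious probes \cite{Bu}.

In \cite{OAI} the thinning error is controlled by a construction of
rare resonant cells in the plane. Our main new ingredient is
Lemma~\ref{lem:error}, which controls it by a Hardy-space norm, using
only the randomness at one neighboring site. It holds on any graph of
bounded degree. This is what makes the bounds quantitative and
uniform in the cross section.

\subsection{Assumptions}\label{sec:assume}

By $\A$ we mean the following three conditions.
\begin{enumerate}
\item[$\A1$] $1\le|\V_n|\le W$ for all $n$. The matrix $A$ is real
and symmetric, and $A_{xy}=0$ if $|n(x)-n(y)|>1$. Each row has at
most $\Delta$ non-zero entries, and $\sum_y|A_{xy}|\le\Delta$.
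\item[$\A2$] The $V_x$ are independent with a common density $\rho$.
The function $\rho$ is absolutely continuous and
$I:=\int_{\{\rho>0\}}(\rho')^2/\rho<\infty$.
\item[$\A3$] There is $D<\infty$ with $0<\pi(1+v^2)\rho(v)\le D$ for
all $v\in\R$.
\end{enumerate}
Note that $\A2$ makes $\rho$ bounded, and that $D\ge1$. We write
$y\sim x$ if $y\ne x$ and $A_{xy}\ne0$. The letter $C$ denotes
constants which never depend on $W$, on $L$, or on the volume.

All Green functions below have the form
$G=(H^{(\Omega)}-E-\im\eta)^{-1}$, with $\Omega$ finite and
$\eta\ge0$ diagonal. In Section~\ref{sec:ohm} the potential is also
set to zero on some sites where $\eta>0$. Such an inverse exists
almost surely. Indeed, the determinant is a polynomial in the
remaining $V_x$, and the coefficient of their product is the
determinant of a (possibly empty) block with negative definite
imaginary part. The resolvent identity gives
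\begin{equation}\label{eq:ward}
  \Im G\ =\ G^*\eta G\ =\ G\eta G^*,\qquad\text{and hence}\qquad
  \Vert\eta^{1/2}G\eta^{1/2}\Vert\le1 .
\end{equation}

\subsection{Outline}

Section~\ref{sec:conseq} derives \eqref{eq:dyn} and \eqref{eq:lyap}.
Section~\ref{sec:buffer} proves the estimate for a single joint,
which is iterated in Section~\ref{sec:crit} to give
Theorem~\ref{thm:crit}. Theorem~\ref{thm:ohm} is proved in
Section~\ref{sec:ohm}, independently of the preceding sections. The
two are combined in Section~\ref{sec:appl}. The appendix comments on
the assumptions.

\section{From resolvent bounds to correlators and Lyapunov exponents}
\label{sec:conseq}

In this section we assume \eqref{eq:main} and put $s=1/12$.

\subsection{Eigenfunction correlators}

The argument is that of Aizenman \cite{A}. Fix $\Lambda$ and
$x,y\in\Lambda$. By the Schur complement formula,
\begin{equation}
  G_\Lambda(x,x;E)=\frac1{V_x-\Sigma(E)},\qquad
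  G_\Lambda(x,y;E)=\frac{\vartheta(E)}{V_x-\Sigma(E)},
\end{equation}
where $\Sigma$ and $\vartheta$ are rational functions independent of
$V_x$, and $\Sigma'\ge1$. Let $P_E$ be the eigenprojections of
$H^{(\Lambda)}$. Those with $P_E(x,x)>0$ correspond to the solutions
of $\Sigma(E)=V_x$. For them $P_E(x,x)=1/\Sigma'(E)$ and
$P_E(x,y)=\vartheta(E)/\Sigma'(E)$. Set
\begin{equation}
  Q_t\ :=\ \sum_{E\in\J:\ \Sigma(E)=V_x}
  \frac{|\vartheta(E)|^t}{\Sigma'(E)} .
\end{equation}
Then $Q_1=\sum_{E\in\J}|P_E(x,y)|$ and
$Q_2\le\sum_EP_E(y,y)=1$. H\"older's inequality gives
$\E(Q_1)\le\E(Q_s)^{1/(2-s)}$.

By $\A3$ we have
$\rho(u)\le C(1+|u|)^{-s}\le C\int|v-u|^{-s}\rho(v)\,\di v$.
Changing variables from $V_x$ to $E$, we get
\begin{equation}
  \E(Q_s)\ =\ \E\int_\J\rho(\Sigma(E))\,|\vartheta(E)|^s\,\di E
  \ \le\ C\int_\J\E\big(|G_\Lambda(x,y;E)|^s\big)\,\di E .
\end{equation}
This proves \eqref{eq:dyn} for $H^{(\Lambda)}$. Finitely supported
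vectors form a core for $H$, so $H^{(\Lambda)}\to H$ in the strong
resolvent sense as $\Lambda\uparrow\V$. The total variation of a
spectral measure on the open set $\J$ is lower semicontinuous in this
limit. Fatou's lemma now gives \eqref{eq:dyn}.

\subsection{Transfer matrices}

Let $\Lambda$ consist of the slices $1,\dots,n$, and let $G_{1n}$ be
the $W\times W$ corner block of $G_\Lambda$. A solution of
$H\psi=E\psi$ with $\psi_0=0$ satisfies
$\psi_1=-G_{1n}\psi_{n+1}$. The $n$-step transfer matrix therefore
expands a $W$-dimensional subspace by at least $\norm{G_{1n}}^{-1}$,
and its $W$-th singular value is at least this large. By
\eqref{eq:main},
$\E(\norm{G_{1n}}^s)\le CW^2\e^{-(n-1)/\xi}$. The Borel--Cantelli
lemma yields \eqref{eq:lyap}.

\section{Averaging over a buffer}\label{sec:buffer}

\subsection{A collective coupling}

The potential on a set of $N$ sites can be shifted by $N^{-1/2}$
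without much change in its law. We use this in the following form.

\begin{lem}\label{lem:line}
Assume $\A2$. Let $B$ be a finite set and $\delta,\ell>0$. Suppose
that a Borel set $\mathcal E\subset\R^B$ satisfies
\begin{equation}
  \big|\{c\in[0,\ell]:\ V^0+c\1_B\in\mathcal E\}\big|\ \le\
  \delta\,\ell\qquad\text{for all }V^0\in\R^B .
\end{equation}
Then $\Pr(V|_B\in\mathcal E)\le\delta\,(1+\ell\sqrt{I|B|})$.
\end{lem}

\begin{proof}
Let $\varpi$ be the joint density, and let $\partial$ denote the
derivative in the direction $\1_B$. Cut each line in that direction
into segments $J$ of parameter length $\ell$. On each of them,
\[
  \int_{J\cap\mathcal E}\varpi\ \le\ \delta\ell\,\sup_J\varpi
  \ \le\ \delta\int_J\big(\varpi+\ell|\partial\varpi|\big).
\]
Sum over the segments and integrate over the lines. It remains to
note that
\[
  \int|\partial\varpi|\ =\
  \E\Big|\sum_{x\in B}\frac{\rho'}{\rho}(V_x)\Big|
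  \ \le\ \sqrt{I|B|},
\]
since the summands are independent, with mean zero and variance $I$.
\end{proof}

For a buffer, $|B|\le2W^2$. The lemma thus applies with $\ell=\sigma$
at a cost independent of $W$.

\subsection{A decoupling lemma}

Let $\Lambda$ be an interval containing a buffer $B$. Let $\Lambda_-$
consist of $B$ and the part of $\Lambda$ to its left, and $\Lambda_+$
of $B$ and the part to its right. Let $\eta\ge0$ be a non-random
diagonal matrix, and set
\begin{equation}
  \mathcal H=H^{(\Lambda)}-E-\im\eta,\qquad
  \mathcal H_\pm=H^{(\Lambda_\pm)}-E-\im\eta-\im\sigma\1_B ,
\end{equation}
with inverses $G$ and $G_\pm$. Take non-random matrices $X_\pm$ with
\[
  X_-=\1_{\Lambda_-\setminus B}\,X_-,\qquad
  X_+=X_+\,\1_{\Lambda_+\setminus B},
\]
and define
\begin{equation}
  M_-=\sigma^{1/2}\,\1_B\,G_-X_-,\qquad
  M_+=\sigma^{1/2}X_+G_+\1_B .
\end{equation}

\begin{lem}\label{lem:joint}
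Assume $\A1$ and $\A2$. Almost surely
\begin{equation}\label{eq:joint}
  \hs{X_+GX_-}\ =\ Z\,\hs{M_+}\hs{M_-},
\end{equation}
where $Z\ge0$ is a function of the potential in $\Lambda$ and
\begin{equation}\label{eq:Ztail}
  \Pr\big(Z>t\ \big|\ V_x,\ x\notin B\big)\ \le\ C/t .
\end{equation}
The constant depends only on $\Delta$ and $I$.
\end{lem}

\begin{proof}
Fix the potential outside $B$, so that the restriction of
$\mathcal H$ to $\Lambda\setminus B$ is invertible. Then
$\mathcal H_\pm$ are invertible for all values of the potential on
$B$. Fix a reference value $V^0$ on $B$. A superscript $c$ will
indicate evaluation at $V^0+c\1_B$, where $0\le c\le\sigma$. Symbols
without it refer to $V^0$.

Let $\Theta$ be the function of $n(x)$ which is $0$ up to the first
slice of $B$, is $1$ from the last slice of $B$ on, and is linear in
between. Put $\Theta'=1-\Theta$. The commutator $[A,\Theta]$ is
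supported in $B\times B$, and $\norm{[A,\Theta]}\le\Delta\sigma$.
Define the operators on $\ell^2(B)$
\begin{equation}
  R_+=\sigma^{-1}\big([A,\Theta]-(c+\im\sigma)\Theta\big),\qquad
  R_-=\sigma^{-1}\big([A,\Theta]-(c+\im\sigma)\Theta'\big).
\end{equation}
Extending them by zero, we have
\[
  \mathcal H_+\Theta=\Theta\mathcal H^c+\sigma R_+,\qquad
  \mathcal H^c\Theta'=\Theta'\mathcal H_--\sigma R_- .
\]
These give the geometric resolvent identities
\[
  X_+G^cX_-=\sigma X_+G_+R_+G^cX_-,\qquad
  G^cX_-=(\Theta'+\sigma G^cR_-)\,G_-X_- .
\]
Moreover $\1_BG^c\1_B=(K+c)^{-1}$, where $K$ is the Schur complement
of $\mathcal H$ on $B$. It is independent of $c$, and $\Im K\le0$.
For all but finitely many $c$ we obtain
\begin{equation}\label{eq:repr}
  X_+G^cX_-\ =\ M_+R_+\big(\Theta'+\sigma(K+c)^{-1}R_-\big)M_- .
\end{equation}
In particular, $X_+GX_-$ vanishes if $M_+$ or $M_-$ does. So
\eqref{eq:joint} defines $Z$, and we put $Z=0$ in that case.

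Write $R_\pm=R_\pm^{(0)}+(c/\sigma)R_\pm^{(1)}$. The two coefficients
are independent of $c$ and have norm at most $\Delta+1$. By
\eqref{eq:repr},
\[
  \hs{X_+G^cX_-}\le C\hs{M_+}\hs{M_-}
  +\sigma\sum_{j,k=0}^1\big\Vert M_+R_+^{(j)}(K+c)^{-1}
  R_-^{(k)}M_-\big\Vert_{HS}.
\]
Applying Lemma~\ref{lem:weak} to the four terms, we find
\begin{equation}\label{eq:frozen}
  \big|\{c\in[0,\sigma]:\
  \hs{X_+G^cX_-}>t\hs{M_+}\hs{M_-}\}\big|\ \le\ C\sigma/t .
\end{equation}

Next we replace $M_\pm$ by $M_\pm^c$. The resolvent identity gives
\[
  M_-=(1+c\,\1_BG_-\1_B)M_-^c,\qquad
  M_+=M_+^c(1+c\,\1_BG_+\1_B).
\]
By \eqref{eq:ward}, $\norm{\1_BG_\pm\1_B}\le1/\sigma$. Hence
$\hs{M_\pm}\le2\hs{M_\pm^c}$, and \eqref{eq:frozen} implies
\[
  |\{c\in[0,\sigma]:\ Z^c>t\}|\ \le\ 4C\sigma/t .
\]
This holds for every $V^0$, so Lemma~\ref{lem:line} yields
\eqref{eq:Ztail}.
\end{proof}

\section{The finite-volume criterion}\label{sec:crit}

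\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Assume $n(x)\le n(y)$, and let
\[
  \nu=\Big\lfloor\frac{n(y)-n(x)}{L+W+1}\Big\rfloor .
\]
It suffices to show $\E(|G_\Lambda(x,y;E)|^{1/12})\le C\e^{-\nu}$.

For $\nu=0$, apply Lemma~\ref{lem:weak} to the Schur complement on
the set $\{x,y\}$, and then Lemma~\ref{lem:line} with $\ell=1$. This
gives $\Pr(|G_\Lambda(x,y;E)|>t)\le C/t$, which is enough.

For $\nu\ge1$, place buffers $B_1,\dots,B_\nu$ from left to right,
strictly between the slices of $x$ and $y$, with $L$ slices between
consecutive ones. Let $T_k$ be the matrix \eqref{eq:g} for the sample
which begins with $B_k$ and ends with $B_{k+1}$. Let $\Lambda_k$ be
the part of $\Lambda$ up to and including $B_k$, and let $\Lambda'$
be the part from $B_\nu$ onward, $B_\nu$ included. Set
\begin{align*}
  \phi_k&=\sigma^{1/2}\,\1_{B_k}
  \big(H^{(\Lambda_k)}-E-\im\sigma\1_{B_k}\big)^{-1}\delta_x,\\
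  \phi'&=\sigma^{1/2}\,\1_{B_\nu}
  \big(H^{(\Lambda')}-E-\im\sigma\1_{B_\nu}\big)^{-1}\delta_y .
\end{align*}
By \eqref{eq:ward}, $\norm{\phi_1}^2$ is the imaginary part of a
diagonal Green function at $x$. Its integral over $V_x\in\R$ is at
most $\pi$. The same applies to $\phi'$ at $y$, so
\begin{equation}\label{eq:ends}
  \E(\norm{\phi_1}^2),\ \E(\norm{\phi'}^2)\ \le\
  \pi\norm\rho_\infty .
\end{equation}

For $k<\nu$, apply Lemma~\ref{lem:joint} in $\Lambda_{k+1}$ with
\[
  B=B_k,\qquad\eta=\sigma\1_{B_{k+1}},\qquad X_-=\delta_x,\qquad
  X_+=\sigma^{1/2}\1_{B_{k+1}} .
\]
Then $M_-=\phi_k$ and $M_+=T_k$, so
$\norm{\phi_{k+1}}=Z_k\hs{T_k}\norm{\phi_k}$. Apply the lemma once
more in $\Lambda$, with $B=B_\nu$, $\eta=0$, $X_-=\delta_x$ and
$X_+=\delta_y^\top$. Altogether,
\begin{equation}\label{eq:product}
  |G_\Lambda(x,y;E)|\ =\ \norm{\phi_1}\,\norm{\phi'}\,
  \prod_{k=1}^{\nu}Z_k\,\prod_{k=1}^{\nu-1}\hs{T_k}.
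\end{equation}

Split each of the two products according to the parity of $k$. The
$T_k$ of one parity are independent, and
$\E(\hs{T_k}^{1/2})\le g_*^{1/4}$. By \eqref{eq:Ztail}, the average
of $Z_k^{1/2}$ over the potential in $B_k$ is at most a constant
$C_1$. Since $Z_j$ does not depend on that potential for $j\le k-2$,
the $Z_k^{1/2}$ of one parity can be averaged one at a time, from
right to left. H\"older's inequality with six factors and
\eqref{eq:ends} now give
\begin{equation}
  \E\big(|G_\Lambda(x,y;E)|^{1/12}\big)\ \le\
  C\,\big(C_1g_*^{1/4}\big)^{(\nu-1)/6}.
\end{equation}
Choose $g_*$ so that $C_1g_*^{1/4}=\e^{-6}$.
\end{proof}

\section{The conductance bound}\label{sec:ohm}

Fix $|E|\le E_0$ and a sample $\Gamma$ of length $L\ge W$, with
buffers $B,B'$. Its number of sites $N$ satisfies $L\le N\le5WL$.

We start from a system with an absorber at every site, for which
Ohm's law is elementary. We then replace the absorbers gradually by
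the random potential. If the replacement values were exactly Cauchy,
the Dirichlet form defined below could only decrease on average. For
a general $\rho$ we order the replacements so that the later values
are closer and closer to Cauchy, and we estimate the error.

\subsection{Ports and their Dirichlet form}

In a \emph{configuration}, each site of $\Gamma$ is either
\emph{closed}, with a real potential $v_x$, or \emph{open}, in which
case $v_x=0$. Each open site $x$ carries a \emph{port}, represented
by the vector $\delta_x$ and also labeled $x$. In addition, each
$x\in B\cup B'$ carries a permanent port, represented by
$\sigma^{1/2}\delta_x$. A site may thus carry two ports. Let $U$ be
the matrix with all these vectors as columns, and put
\begin{equation}
  G=\big(A^{(\Gamma)}+v-E-\im UU^\top\big)^{-1},\qquad
  S=1+2\im\,U^\top GU .
\end{equation}
The scattering matrix $S$ is symmetric, because $A$ is real. It is
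unitary, by \eqref{eq:ward} with $\eta=UU^\top$.

Let $F$ be the function of $n(x)$ which is $0$ on $B$, is $1$ on
$B'$, and is linear in between. Then $|F_x-F_y|\le1/L$ for $x\sim y$.
For a port $a$, let $F_a$ be the value of $F$ at its site. Define
\begin{equation}
  \M_a=\sum_{a'}|S_{aa'}|^2(F_a-F_{a'})^2,\qquad
  \Q=\frac12\sum_a\M_a=\frac12\hs{[F,S]}^2 .
\end{equation}
There are at most $2N$ ports, so $0\le\Q\le N$.

If all sites are closed and $v=V$, then $\Q=g_\Gamma(E)$. If all
sites are open, then $\norm G\le1$, and \eqref{eq:ward} gives
$\norm{GU},\Vert U^\top G\Vert\le1$. Since
$[F,S]=2\im\,U^\top G[A,F]GU$, we get
\begin{equation}\label{eq:allopen}
  \Q\ \le\ 2\big\Vert[A^{(\Gamma)},F]\big\Vert_{HS}^2\ \le\
  2\Delta^2N/L^2\qquad\text{if all sites are open.}
\end{equation}

Now let $x$ be open, and put $b=S_{xx}=1+2\im G_{xx}$. Closing $x$
with the value $v$ adds $v+\im$ to one diagonal entry of $G^{-1}$. We
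describe the value by $z=(v+\im)/(v-\im)\in\T$, and write
\begin{equation}
  \tau_b(z)\ :=\ \frac{z}{1-bz}.
\end{equation}
One has $1+(v+\im)G_{xx}=-(v-\im)(1-bz)/(2\im)$. The rank-one
perturbation formula therefore gives, for the new matrices $S^z$ and
$G^z$,
\begin{align}
  S^z_{aa'}&=S_{aa'}+\tau_b(z)\,S_{ax}S_{xa'}
  \qquad(a,a'\ne x),\label{eq:closeS}\\
  |G^z_{yx}|&=\frac{2|\tau_b(z)|}{|v-\im|}\,|G_{yx}|
  \ \le\ 2|\tau_b(z)|\,|G_{yx}| .\label{eq:closeG}
\end{align}
If $|b|=1$, then $S_{ax}=0$ for $a\ne x$. In that case $\M_x=0$, and
closing $x$ changes no other entry of $S$. Any expression containing
the factor $\M_x$ is then understood to vanish.

For a bounded function $k$ on $\T$, define an analytic function in
the unit disk by
\begin{equation}\label{eq:mu}
  \mu[k](b)\ :=\ \int k\,\tau_b\,\di m\ =\
  \sum_{j\ge0}b^j\int z^{j+1}k(z)\,\di m(z).
\end{equation}
It vanishes if $k$ is constant, which is the case of a Cauchy value.
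The next lemma is from \cite[Section~3]{OAI}. We include its short
proof.

\begin{lem}\label{lem:close}
Let $x$ be open, and let $\Q^z$ be the value of $\Q$ after $x$ is
closed at $z$. For bounded $k\ge0$,
\begin{equation}
  \int(\Q^z-\Q)\,k(z)\,\di m(z)\ \le\
  2\,\big|\mu[k](S_{xx})\big|\,\M_x .
\end{equation}
\end{lem}

\begin{proof}
Subtract a constant from $F$ so that $F_x=0$. By unitarity,
$\Q=\sum_aF_a^2-\sum_{a,a'}F_aF_{a'}|S_{aa'}|^2$, and the port $x$
contributes to neither sum. Put $u_a=F_aS_{ax}$, so that
$\norm u^2=\M_x$. By \eqref{eq:closeS} and the symmetry of $S$,
\[
  \Q^z-\Q\ =\ -2\Re\big(\tau_b(z)\,u^\top\overline Su\big)
  -|\tau_b(z)|^2\Big(\sum_aF_a|S_{ax}|^2\Big)^2 .
\]
Drop the last term, integrate, and use
$|u^\top\overline Su|\le\norm u^2$.
\end{proof}

\subsection{An interpolation}

For $q>0$ we generate a random configuration as follows.
Independently at each site, draw $z$ from $f\,\di m$. Make the site
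open with probability $q/(q+f(z))$, and otherwise close it at $z$.
The resulting single-site law is
\begin{equation}
  \lambda_q=p(q)\,\delta_{\rm open}+\frac{f^2}{q+f}\,\di m,\qquad
  p(q)=\int\frac{qf}{q+f}\,\di m\ \ge\ \frac q{q+D}.
\end{equation}
We write $\E_q$ for the expectation, and $\E_q^x$ for the expectation
conditioned on $x$ being open. As $q\to\infty$, $\lambda_q$ tends to
$\delta_{\rm open}$. It is continuously differentiable in the total
variation norm, with
\begin{equation}\label{eq:kq}
  \partial_q\lambda_q=\Big(\int k_q\,\di m\Big)\delta_{\rm open}
  -k_q\,\di m,\qquad k_q:=\Big(\frac f{q+f}\Big)^2 .
\end{equation}
So $k_q$ is the function to be used in Lemma~\ref{lem:close}. For
small $q$ it is nearly constant, except near $z=1$, which corresponds
to $v=\infty$.

Put $\kappa=\Delta+E_0+2$. For $\mu$ in the Hardy space $H^1$ of the
disk, let
\begin{equation}
  \norm\mu_*\ :=\ \int_\T|\mu|\,\di m\ +
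  \sup_{|b|<1,\ |b-1|\ge1/\kappa}|\mu(b)| .
\end{equation}

\begin{lem}\label{lem:norm}
$\norm{\mu[k_q]}_*\le C\eps_r(q)$ for $q\le1$, and
$\norm{\mu[k_q]}_*\le Cq^{-2}$ for $q>1$.
\end{lem}

\begin{proof}
Put $h=k_q-1$ if $q\le1$, and $h=k_q$ otherwise. Then
$\mu[k_q]=\mu[h]$. In the first case $|h|\le2q/(q+f)$, and in the
second $|h|\le D^2q^{-2}$. So $\norm h_{L^r}$ obeys the asserted
bound. By the M.~Riesz theorem \cite[Chapter~III]{Ga}, the map
\eqref{eq:mu} is bounded from $L^r$ to $H^r\subset H^1$. This takes
care of the integral in $\norm\cdot_*$.

For the supremum, fix a smooth $\chi:\T\to[0,1]$ which is $0$ for
$|z-1|\le1/(4\kappa)$ and $1$ for $|z-1|\ge1/(2\kappa)$. If
$|b-1|\ge1/\kappa$, then $|\tau_b|\le2\kappa$ on the support of
$1-\chi$. Hence $|\mu[(1-\chi)h](b)|\le2\kappa\norm h_{L^1}$.

The Cauchy--Schwarz inequality, applied to the series in
\eqref{eq:mu}, gives $|\mu[\chi h](b)|\le C\norm{(\chi h)'}_{L^2}$.
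On the support of $\chi$, the function $f$ is bounded away from zero,
and $f'$ is square integrable by $\A2$. As $h'=2qff'/(q+f)^3$, we get
$\norm{(\chi h)'}_{L^2}\le C\min(q,q^{-2})$. Finally,
$q\le(1+D)\eps_r(q)$ for $q\le1$.
\end{proof}

\subsection{Averaging over a neighboring site}

Near $b=1$ the function $\mu[k_q]$ need not be small. We must show
that this region has little weight, where the weight includes the
factor $\M_x$. The first step says that opening a site cannot
increase an amplitude by more than a constant factor, in the mean
square.

\begin{lem}\label{lem:open}
Extend $\tau_b$ by $\tau_b({\rm open})=0$. For $|b|<1$, $q>0$ and
$w,w'\in\C$,
\begin{equation}
  |w|^2\ \le\ 32D^2\int|w+\tau_bw'|^2\,\di\lambda_q .
\end{equation}
\end{lem}

\begin{proof}
Let $w\ne0$ and $\zeta=b-w'/w$. On $\T$,
\[
  |w+\tau_b(z)w'|\ =\ |w|\,\frac{|1-\zeta z|}{|1-bz|}
  \ \ge\ \tfrac12|w|\,|1-\zeta z| .
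\]
The inequality $|1-\zeta z|<1/(2D)$ confines $z$ to an arc of
$m$-measure at most $1/(4D)$. That arc has probability at most $1/4$
under $f\,\di m$. If the value drawn lies outside it, the integrand
is at least $|w|^2/(16D^2)$, whether or not the site is then made
open.
\end{proof}

\begin{lem}\label{lem:error}
For $\mu\in H^1$, $q>0$ and $x\in\Gamma$,
\begin{equation}\label{eq:error}
  \E_q^x\big(|\mu(S_{xx})|\,\M_x\big)\ \le\ C\norm\mu_*
  \Big(\E_q^x(\M_x)+\sum_{y\in\Gamma,\ y\sim x}\E_q^y(\M_y)
  +L^{-2}\Big).
\end{equation}
\end{lem}

\begin{proof}
The event $|S_{xx}-1|\ge1/\kappa$ contributes at most
$\norm\mu_*\E_q^x(\M_x)$. On its complement,
$|G_{xx}|<1/(2\kappa)$. The entry $(x,x)$ of the identity $G^{-1}G=1$
reads
\[
  (G^{-1})_{xx}G_{xx}+\sum_{y\sim x}A_{xy}G_{yx}=1,
  \qquad |(G^{-1})_{xx}|\le\kappa .
\]
Hence the complement is covered by the events
\[
  \mathcal E_y=\{|G_{xy}|\ge1/(2\kappa)\},\qquad
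  y\in\Gamma,\ y\sim x .
\]

Fix such a $y$, and freeze the states of all sites other than $x$ and
$y$. Mark with a tilde the quantities of the configuration in which
both are open. Put
\[
  \theta=\widetilde S_{xy},\qquad
  \tau=\tau_{\widetilde S_{yy}},\qquad
  \mathcal R=\widetilde\M_x+\widetilde\M_y+L^{-2}.
\]
We claim that, with $x$ open and the state of $y$ as the variable of
integration,
\begin{equation}\label{eq:claim}
  \int\1_{\mathcal E_y}\,|\mu(S_{xx})|\,\M_x\,\di\lambda_q
  \ \le\ C\,\mathcal R\int_\T|\mu|\,\di m .
\end{equation}
If $\theta=0$, then $\mathcal E_y$ is a null event, by
\eqref{eq:closeG}. So assume $\theta\ne0$, which implies
$|\widetilde S_{yy}|<1$. We shall use the Poisson majorization
\begin{equation}\label{eq:poisson}
  |\mu(b)|\le\int P(b,\zeta)|\mu(\zeta)|\,\di m(\zeta),\qquad
  P(b,\zeta)=\frac{1-|b|^2}{|\zeta-b|^2}\le\frac2{1-|b|}.
\end{equation}

\emph{The site $y$ is open.} On $\mathcal E_y$ we have
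$|\theta|\ge1/\kappa$. Unitarity gives
$1-|\widetilde S_{xx}|^2\ge\kappa^{-2}$, so
$|\mu(\widetilde S_{xx})|\le4\kappa^2\int|\mu|\,\di m$. This state
therefore contributes no more than the right side of
\eqref{eq:claim}.

\emph{The site $y$ is closed at $z$.} By \eqref{eq:closeS},
\begin{equation}\label{eq:row}
  S_{xa}=\widetilde S_{xa}+\tau(z)\,\theta\,\widetilde S_{ya}
  \qquad(a\ne y).
\end{equation}
In particular $b(z):=S_{xx}=\widetilde S_{xx}+\tau(z)\theta^2$ is a
non-constant M\"obius function of $z$, and
$|b'(z)|=|\theta\tau(z)|^2$ on $\T$. From \eqref{eq:row} and
$|F_x-F_y|\le1/L$,
\[
  \M_x\ \le\ 2\widetilde\M_x
  +4|\theta\tau(z)|^2\big(\widetilde\M_y+L^{-2}\big).
\]
By \eqref{eq:closeG}, $|G_{xy}|\le|\theta\tau(z)|$. Thus
$|b'(z)|\ge1/(2\kappa)^2$ on $\mathcal E_y$, and consequently
\begin{equation}\label{eq:speed}
  \1_{\mathcal E_y}\,\M_x\ \le\ C\,\mathcal R\,|b'(z)| .
\end{equation}
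That is, the weight is dominated by the speed at which $S_{xx}$
moves.

As $z$ runs over $\T$, the point $b(z)$ runs once around a circle in
the closed unit disk. Let $b_*$ be its center and
$\varrho\le1-|b_*|$ its radius. If the circle is $\T$ itself, then
$\M_x=0$ and there is nothing to prove. Otherwise it meets $\T$ in at
most one point. The mean of the positive harmonic function
$P(\cdot,\zeta)$ over the circle is then at most $P(b_*,\zeta)$. (In
the tangent case, shrink the circle and use Fatou's lemma.) So
\[
  \int P(b(z),\zeta)\,|b'(z)|\,\di m(z)\ \le\
  \varrho\,P(b_*,\zeta)\ \le\ 2 ,
\]
and \eqref{eq:poisson} gives
\begin{equation}\label{eq:gabriel}
  \int|\mu(b(z))|\,|b'(z)|\,\di m(z)\ \le\ 2\int_\T|\mu|\,\di m .
\end{equation}
This is a special case of an inequality of Gabriel \cite{Gab}. The
closed part of $\lambda_q$ is at most $D\,\di m$, so
\eqref{eq:speed} and \eqref{eq:gabriel} prove \eqref{eq:claim}.

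It remains to remove the tildes. Apply Lemma~\ref{lem:open} to each
entry in \eqref{eq:row}. The term $a=y$ of $\widetilde\M_x$ is at
most $L^{-2}$, so
\[
  \widetilde\M_x\ \le\ 32D^2\int\M_x\,\di\lambda_q+L^{-2},
\]
where again $x$ is open and the state of $y$ is integrated. This also
holds, trivially, when $\theta=0$. The same inequality is true with
$x$ and $y$ exchanged. The average of $\mathcal R$ over the frozen
sites is therefore at most
$C(\E_q^x(\M_x)+\E_q^y(\M_y)+L^{-2})$. Summing \eqref{eq:claim} over
the at most $\Delta$ neighbors gives \eqref{eq:error}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ohm}}

Let $\Phi(q)=\E_q(\Q)+N/L^2$. By \eqref{eq:kq} and
Lemma~\ref{lem:close},
\[
  -\Phi'(q)\ =\ \sum_{x\in\Gamma}\E_q^x\int(\Q^z-\Q)\,k_q\,\di m
  \ \le\ 2\sum_{x\in\Gamma}
  \E_q^x\big(|\mu[k_q](S_{xx})|\,\M_x\big).
\]
Each site is open with probability $p(q)$, so
\[
  \sum_{x\in\Gamma}\E_q^x(\M_x)\ =\
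  \frac1{p(q)}\,\E_q\Big(\sum_{x\text{ open}}\M_x\Big)
  \ \le\ \frac{2\,\E_q(\Q)}{p(q)} .
\]
Together with Lemma~\ref{lem:error} this gives
\begin{equation}
  -\Phi'(q)\ \le\ C\,(1+q^{-1})\,\norm{\mu[k_q]}_*\,\Phi(q).
\end{equation}
By \eqref{eq:allopen}, $\Phi(\infty)\le CN/L^2$. Integrating and
using Lemma~\ref{lem:norm}, we obtain
\begin{equation}\label{eq:gronwall}
  \Phi(N^{-4})\ \le\ C\,\frac N{L^2}\,
  \exp\Big(C\int_{N^{-4}}^1\eps_r(q)\,\frac{\di q}q\Big).
\end{equation}

Finally we compare the case $q=N^{-4}$ with the true potential. The
values $z_x$ drawn in the construction have the true law. The event
that $f(z_x)<N^{-3}$ for some $x\in\Gamma$ has probability at most
$N^{-2}$, so it contributes at most $1/N$ to $\E(g_\Gamma)$. Outside
this event, the conditional probability that all sites are closed is
at least $(1+1/N)^{-N}\ge1/\e$. When they are, $\Q=g_\Gamma$. Hence
\[
  \E(g_\Gamma)\ \le\ \e\,\E_{N^{-4}}(\Q)+1/N
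  \ \le\ \e\,\Phi(N^{-4}),
\]
where the last step uses $L\le N$. Since $N\le5WL$, the bound
\eqref{eq:gronwall} implies \eqref{eq:ohm}. \qed

\section{Applications: results for distinct tails}\label{sec:appl}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:crit}, it is enough to find an integer $L\ge W$
for which the right side of \eqref{eq:ohm} is at most $g_*$. We may
then take $\xi=3L$.

(i) Take $r=2$. Since $\eps_2(q)\to0$, for every $\delta>0$ we have
\[
  \E(g_\Gamma)\ \le\ C_\delta\,W^{1+\delta}L^{\delta-1}.
\]
Choose $\delta=\eps/(2+\eps)$ and $L=\lceil C'W^{1+\eps}\rceil$. The
bound becomes $C_\delta(C')^{\delta-1}$, which is at most $g_*$ for
large $C'$.

For the other two cases assume \eqref{eq:tail}. If $q$ is small, the
inequality $f\le\sqrt q$ forces $|v|\ge c'(\log1/q)^{1/\alpha}$. The
Cauchy law gives this set a mass of at most
$C(\log1/q)^{-1/\alpha}$. Therefore, for $q\le1$,
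\begin{equation}
  \eps_r(q)\ \le\ \sqrt q+m(f\le\sqrt q)^{1/r}
  \ \le\ C\big(\log(\e/q)\big)^{-1/(\alpha r)} .
\end{equation}

(ii) If $\alpha<1$, choose $1<r<1/\alpha$. Then
$\int_0^1\eps_r(q)\,\di q/q$ is finite, so $\E(g_\Gamma)\le CW/L$.
Take $L$ to be a large multiple of $W$.

(iii) If $\alpha\ge1$, choose $r=1/(\alpha(1-\beta))>1$. Then
\[
  \E(g_\Gamma)\ \le\ C\,\frac WL\,\exp\big(C(\log5WL)^\beta\big).
\]
With $L=W\e^t$, the right side is at most
$C\exp(-t+Ct^\beta+C(\log2W)^\beta)$. As $\beta<1$, this is at most
$g_*$ once $t\ge C'(\log2W)^\beta$, with $C'$ large.
\end{proof}

\appendix

\section{Technical comments}

\noindent(1) \emph{(Time reversal.)} The reality of $A$ is essential
in Section~\ref{sec:ohm}. It makes the discarded term in
Lemma~\ref{lem:close} a square. It also identifies $|b'(z)|$ with the
factor $|\theta\tau(z)|^2$ in Lemma~\ref{lem:error}. One does not
expect Theorem~\ref{thm:main} to hold for all complex Hermitian $A$,
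because of the edge states in a quantum Hall bar.

\smallskip
\noindent(2) \emph{(The size of a buffer.)} Consider $\ell$ slices
with absorption $\sigma$. The operators $R_\pm$ stay bounded if
$\sigma\gtrsim1/\ell$. Lemma~\ref{lem:line} has bounded cost if
$\sigma\lesssim(W\ell)^{-1/2}$. The two requirements become
compatible when $\ell$ is of order $W$. This is also the length at
which Ohm's law makes the conductance of order one, so the buffers
cost only a constant factor in $\xi$.

\smallskip
\noindent(3) \emph{(Bounded potentials.)} Theorem~\ref{thm:crit}
applies to compactly supported densities which satisfy $\A2$. For
these, however, $f$ vanishes on an arc, and $k_q$ does not approach a
constant. What is missing in that case is a substitute for
Theorem~\ref{thm:ohm}.

\end{document}
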